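\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{df}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bfZ{\mathbf{Z}}
\newcommand\fA{\mathfrak{A}}
\newcommand\bE{\mathbf{E}}
\newcommand\rL{\mathrm{L}}
\newcommand\rR{\mathrm{R}}
\newcommand\calN{\mathcal{N}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\erf}{erf}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1.}\ }
\newcommand{\epf}{\hfill{\it End of Proof.}\par\medskip}

\begin{document}
\thispagestyle{empty}
\begin{center}
{\LARGE\bf Area Law, Split Property and $U(1)$ Symmetry\\[2mm]
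in Gapped Quantum Spin Chains\\[2mm]
with Summable Power-Law Interactions}
\\
\bigskip\bigskip
Claude. Autonomous unpublished manuscript
\end{center}
\bigskip\bigskip
{\bf Abstract:} We study gapped ground states of quantum spin chains whose two-body couplings at distance $r$ are $O(r^{-\alpha})$. For every $\alpha>1$ we prove the area law and the split property. Both were known for $\alpha>2$, and an example shows that both fail at $\alpha=1$. We also prove that a non-trivial translation and gauge invariant pure ground state of a spin $1/2$ chain, or of spinless Fermions, is gapless whenever the couplings have a summable decreasing majorant. Many-body terms are allowed in all these results.
\\
\\
{\bf Keywords:} quantum spin chain, long-range interaction, spectral gap, area law, split property, $U(1)$ gauge symmetry.
\\
{\bf AMS subject classification:} 82B10, 82B20

\newpage
\section{Introduction.}\label{Intro}
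For chains with finite range interactions, T.~Matsui \cite{Matsui08} derived two consequences of a spectral gap. The left and right halves of the chain are statistically independent (the {\it split property}), and a translation and gauge invariant ground state of spin $1/2$ or of spinless Fermions is trivial. We extend the first statement for spin chains, and the second for both systems, to all summable power laws.

Two models to keep in mind are
\[
H_{XXX}=\sum_{x<y}J_{xy}\,\vec\sigma_x\cdot\vec\sigma_y,\qquad
H_F=\sum_{x,y}t_{xy}c_x^*c_y+\sum_{x<y}v_{xy}\,c_x^*c_x\,c_y^*c_y ,
\]
with coefficients of size $O(|x-y|^{-\alpha})$ and arbitrary signs. In general we take $H=\sum_X\Psi(X)$, where $\Psi(X)$ is a selfadjoint observable in the finite set $X\subset\bfZ$. Throughout the paper $\Psi(X)=0$ if $|X|>k$, for some fixed $k\ge2$, and
\begin{equation}
\sup_x\sum_{X\ni x}\norm{\Psi(X)}\le J_0<\infty. \label{eqn:sum}
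\end{equation}
Decay is measured by
\begin{multline*}
\norm{\Psi}_\beta=\sup_x\Big\{\norm{\Psi(\{x\})}
+\Big(\sum_{y\ne x}|x-y|^{2\beta}\norm{\Psi(\{x,y\})}^2\Big)^{1/2}\\
+\sum_{X\ni x,\ |X|\ge3}(\diam X)^\beta\norm{\Psi(X)}\Big\}.
\end{multline*}
Two-body couplings of size $O(r^{-\alpha})$ have $\norm{\Psi}_\beta<\infty$ for all $\beta<\alpha-1/2$. Thus $\beta>1/2$ corresponds to $\alpha>1$.

\begin{theorem}\label{th:main}
Let $\Psi$ be translation and $U(1)$ gauge invariant, with $\norm{\Psi}_{1/2}<\infty$. Let $\varphi$ be a pure ground state with the same invariances.
\\
(i) For the spin $1/2$ chain, $\varphi$ has no spectral gap unless it is a fully polarized product state.
\\
(ii) For spinless Fermions, $\varphi$ has no spectral gap unless it is the Fock state or the anti-Fock state.
\end{theorem}
The hypothesis holds for pair couplings bounded by any summable decreasing function $F(r)$, because $rF(r)$ is then bounded and $\sum rF(r)^2<\infty$.

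Statements of this kind go back to E.~Lieb, T.~Schultz and D.~Mattis \cite{LSM}; see also \cite{AffleckLieb}, \cite{YOA}, \cite{Tasaki}. For long-range couplings that transfer charge, they were obtained under the condition $\alpha>2$ by R.~Ma \cite{Ma}, by Y.-N.~Zhou and X.~Li \cite{ZhouLi}, and by R.~Liu, J.~Yi, S.~Zhou and L.~Zou \cite{LYZZ}.

Our principal result requires no symmetry at all. Put $\rL=(-\infty,0]$ and $\rR=[1,\infty)$.

\begin{theorem}\label{th:mainSplit}
Consider a spin chain with $d$ states per site. Suppose that $\norm{\Psi}_\beta\le J$ for some $\beta>1/2$, and let $\varphi$ be a ground state with spectral gap at least $\gamma>0$.
\\
(i) $\varphi$ is equivalent to a product $\psi_\rL\otimes\psi_\rR$ of pure states of the two half chains.
\\
(ii) The entropy of $\varphi$ on any finite interval is bounded by a constant depending only on $d,k,\beta,J$ and $\gamma$.
\\
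(iii) The threshold is optimal. There is a two-body interaction satisfying (\ref{eqn:sum}), $\norm{\Psi}_{1/2}<\infty$ and $\norm{\Psi(\{x,y\})}\le|x-y|^{-1}$, with a gapped ground state that is not split and has unbounded interval entropies.
\end{theorem}

The area law (ii) for finite range is due to M.~Hastings \cite{Hastings}, and it was shown in \cite{Matsui13} that an area law implies the split property. T.~Kuwahara and K.~Saito \cite{KS} proved the area law for finite chains when
\[
\sup_x\sum_{X\ni x,\ \diam X=r}\norm{\Psi(X)}\le Jr^{-\alpha},\qquad \alpha>2,
\]
and \cite{LYZZ} carried it over to infinite chains. To our knowledge these are the best previous results. Theorem \ref{th:mainSplit} lowers the exponent in this condition to $\alpha>3/2$ for $k$-body interactions, and to the optimal $\alpha>1$ for two-body interactions. When $\alpha\le2$, the interaction across a cut can have infinite norm.

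The proof has three ingredients.
\\
(1) Concentration of sums of local observables, which makes long-range couplings act through their square sum. The variance bound for linear sums is in \cite{KAAV}. D.~Kim and T.~Kuwahara \cite{KimKuwahara} recently used square sums to bound entanglement in Kac normalized models with non-summable exponents. Square sums also govern the light cones in the Frobenius norm \cite{ChenLucas}.
\\
(2) Polynomial approximation of $e^{itH}$, in the spirit of \cite{KAAV}. As $H\ge0$, it preserves this concentration for long times. This leads to a locality estimate, Theorem \ref{th:local}, that replaces the Lieb-Robinson bound.
\\
(3) The universal recovery map of D.~Sutter, O.~Fawzi and R.~Renner \cite{SFR}. It produces a trial state of small entanglement with the same marginals as $\varphi$ on both sides of the boundary, so that only boundary terms contribute to its energy.

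We note some limits of the results. Theorem \ref{th:mainSplit} is proved for spins only, and its constant comes from a compactness argument and is not explicit. We do not know whether Theorem \ref{th:main} holds for summable but irregular couplings with $\norm{\Psi}_{1/2}=\infty$.

Section \ref{Cstar} fixes the setting and states the locality estimate, which is proved in Section \ref{Fluct}. Section \ref{SecSplit} contains the proof of Theorem \ref{th:mainSplit} and two corollaries. Theorem \ref{th:main} is proved in Section \ref{SecU1}, using only Lemma \ref{lem:conc} from the two preceding sections.

\section{Infinite Volume Ground States and Spectral Gap.}\label{Cstar}
Let $\fA$ be the UHF algebra $\bigotimes_{\bfZ}M_d({\bf C})$. We write $\fA_\Lambda$ for the subalgebra belonging to $\Lambda\subset\bfZ$, $\varphi_\Lambda$ for the restriction of a state to it, $\fA_{loc}$ for the strictly local observables, and $\tau_j$ for the translations. For Fermions, $\fA$ is the CAR algebra and every $\Psi(X)$ is even.

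By (\ref{eqn:sum}) and the bound $|X|\le k$, the derivation $i[H,\cdot\,]$ generates a time evolution and $\fA_{loc}$ is a core for it \cite[Theorem 6.2.4]{BR}. The same power series argument applies to Fermions.

\begin{df}
A state $\varphi$ is a ground state with spectral gap at least $\gamma$ if
\begin{equation}
\varphi(Q^*[H,Q])\ge\gamma\big(\varphi(Q^*Q)-|\varphi(Q)|^2\big),\qquad Q\in\fA_{loc}. \label{eqn:gap}
\end{equation}
\end{df}
We let $\fA$ act on the GNS space, with cyclic vector $\Omega$, and denote the effective Hamiltonian again by $H$. Then (\ref{eqn:gap}) says that $H\Omega=0$ and $H\ge\gamma$ on $\Omega^\perp$. Since $e^{itH}\in\fA''$ \cite[Proposition 5.3.19]{BR}, the projection onto $\Omega$ lies in $\fA''$, so $\varphi$ is pure. For selfadjoint local $Q$, put $\Var Q=\varphi(Q^2)-\varphi(Q)^2$. Then
\begin{equation}
2\gamma\Var Q\le\varphi([Q,[H,Q]]),\qquad \gamma^2\Var Q\le\norm{[H,Q]\Omega}^2. \label{eqn:var}
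\end{equation}

Until the end of Section \ref{SecSplit} we consider spins, and $\varphi$ satisfies (\ref{eqn:gap}). Except in the proof of Theorem \ref{th:mainSplit} (iii), we assume $\norm{\Psi}_\beta\le J$ with $1/2<\beta<1$. This loses nothing, as $\norm{\Psi}_\beta$ increases with $\beta$. The Schwarz inequality gives
\begin{equation}
\sum_{X\ni x,\ \diam X\ge r}\norm{\Psi(X)}\le Cr^{1/2-\beta},\qquad r\ge1. \label{eqn:tail}
\end{equation}
Here and below, constants depend only on $d,k,\beta,J,\gamma$ and on auxiliary parameters that are held fixed. In particular $J_0$ may be taken to be such a constant.

Choose a selfadjoint basis $1,\sigma^1,\dots,\sigma^D$ of $M_d({\bf C})$ consisting of contractions, where $D=d^2-1$. Set $\tilde\sigma_x^\mu=\sigma_x^\mu-\varphi(\sigma_x^\mu)$. Up to one-site terms and a constant, each pair term has the form
\begin{equation}
\Psi(\{x,y\})=\sum_{\mu,\nu=1}^Dc_{xy}^{\mu\nu}\,\tilde\sigma_x^\mu\tilde\sigma_y^\nu,\qquad c_{xy}^{\mu\nu}\in{\bf R}. \label{eqn:center}
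\end{equation}
Moving the one-site terms into $\Psi(\{x\})$ leaves $[H,\cdot\,]$ unchanged and, by (\ref{eqn:sum}), multiplies $J$ by at most a constant. So we may assume (\ref{eqn:center}) in our estimates.

For a set $P$, let $P(r)=\{x:\dist(x,P)<r\}$. The next theorem says that a centered observable is the sum of a local approximate annihilator of $\Omega$ and its adjoint.

\begin{theorem}\label{th:local}
Let $0<\kappa<\beta$. For every $P$ with $|P|\le k$, every selfadjoint $A\in\fA_P$ with $\norm A\le1$, and every $r\ge1$, there is $a\in\fA_{P(r)}$ such that
\[
a+a^*=A-\varphi(A),\qquad \norm{a\Omega}\le Cr^{-\kappa}.
\]
\end{theorem}
In particular, $|\varphi(AB)-\varphi(A)\varphi(B)|\le2Cr^{-\kappa}\norm{B\Omega}$ for every selfadjoint $B$ supported outside $P(r)$. The exponent is independent of $\gamma$, unlike those found for $1<\alpha\le2$ in \cite{HastingsKoma} and \cite{WangHazzard}.

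\section{Fluctuations and Local Annihilators.}\label{Fluct}
A {\it polynomial of degree $m$ and weight $w$} is a countable sum $Q=\sum_jQ_j$ in which each $Q_j$ is supported on at most $m$ sites and $\sum_j\norm{Q_j}\le w$. The sites need not be close to each other. A {\it fluctuation operator} is an absolutely convergent sum of one of the following two types, to which we assign a size $s(F)$:
\begin{align*}
{\rm(I)}\quad&F=\sum_{|X|\le k}\big(F_X-\varphi(F_X)\big),& s(F)^2&=\sum_x\Big(\sum_{X\ni x}\norm{F_X}\Big)^2,\\
{\rm(II)}\quad&F=\sum_{x<y}\sum_{\mu,\nu}c_{xy}^{\mu\nu}\big(\tilde\sigma_x^\mu\tilde\sigma_y^\nu-\varphi(\tilde\sigma_x^\mu\tilde\sigma_y^\nu)\big),& s(F)^2&=\sum_{x<y}\sum_{\mu,\nu}(c_{xy}^{\mu\nu})^2 .
\end{align*}
The $F_X\in\fA_X$ are selfadjoint and the $c_{xy}^{\mu\nu}$ are real.

\begin{lem}\label{lem:conc}
Let $F$ be a fluctuation operator and $Q$ a polynomial of degree $m$ and weight $w$. Then
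\[
\norm{FQ\Omega}\le Cs(F)\big(m+\log(2+w)\big)^2\big(1+\norm{Q\Omega}\big).
\]
In particular $\norm{F\Omega}\le Cs(F)$. This lemma uses only (\ref{eqn:sum}) and (\ref{eqn:gap}), and $C$ depends only on $d,k,J_0,\gamma$.
\end{lem}

Let $N$ be a large parameter and $\ell=\log N$. A {\it letter} is either $e^{itH}$ with $|t|\le\ell^2$, or a fluctuation operator with $s(F)\le1$ and weight at most $N^3$. For a vector $\xi$, let $\norm\xi_n$ be the supremum of $\norm{\Pi\xi}$ over all products $\Pi$ of at most $n$ letters, the empty product included. Note that $\norm\Pi\le N^{3n}$.

\begin{lem}\label{lem:words}
For each $n$ there are constants $C_n$ and $c_n$ with $\norm\Omega_n\le C_n\ell^{c_n}$.
\end{lem}

\pf{Lemma \ref{lem:conc}}
By approximation, we may take $F$ to be a finite sum. Expand it in monomials of the $\sigma_x^\mu$ for type I, or of the $\tilde\sigma_x^\mu$ for type II. Choose labels $\mu(x)\in\{1,\dots,D\}$ independently and uniformly. Keep the centered monomials that use the label $\mu(x)$ at each of their sites $x$, and multiply a monomial on $j$ sites by $D^j$. The resulting operators have size at most $Cs(F)$, and their average is $F$. Hence we may assume that only one label occurs at each site.

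Now $F$ is diagonal in a product basis on a large finite set of sites. We regard diagonal operators as random variables, with expectation $\bE$ given by $\varphi$ and with $L^p$ norms $|\cdot|_p$. Let $\osc_Zf$ be the oscillation of $f$ as the coordinates in $Z$ vary and the others stay fixed. With the coordinates outside $Z$ fixed, $[f,[\Psi(Z),f]]$ has norm at most $\norm{\Psi(Z)}(\osc_Zf)^2$. So (\ref{eqn:var}) yields, for real $f$,
\begin{equation}
2\gamma\Var f\le\sum_Z\norm{\Psi(Z)}\,\bE(\osc_Zf)^2. \label{eqn:poincare}
\end{equation}

We pass to higher moments in the standard way (cf.\ \cite{AidaStroock}, \cite{AdamczakWolff}). Let $\bE f=0$, let $p\ge2$ be a power of two, and put
\[
G^2=\sum_Z\norm{\Psi(Z)}(\osc_Zf)^2+\max_{|Z|\le k}(\osc_Zf)^2 .
\]
For $|Z|\le k$ we have $\osc_Z|f|^p\le p(|f|+G)^{p-1}\osc_Zf$. Applying (\ref{eqn:poincare}) to $|f|^p$ and using H\"older's inequality,
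\[
|f|_{2p}^{2p}\le|f|_p^{2p}+Cp^2\big(|f|_{2p}+|G|_{2p}\big)^{2p-2}|G|_{2p}^2 .
\]
If $|f|_{2p}\ge C'p|G|_{2p}$ with $C'$ large, the last term is at most $\frac12|f|_{2p}^{2p}$. Therefore $|f|_{2p}\le\max\{2^{1/(2p)}|f|_p,\,C'p|G|_{2p}\}$. Starting from $|f|_2\le C|G|_2$, we obtain
\begin{equation}
|f|_p\le Cp\,|G|_p. \label{eqn:Lp}
\end{equation}

For type I, set $g_x=\sum_{X\ni x}\norm{F_X}$. For type II, drop the labels, extend $c_{xy}$ symmetrically with $c_{xx}=0$, and set
\[
L_x=\sum_yc_{xy}\tilde\sigma_y,\qquad g_x=|L_x|+\Big(\sum_yc_{xy}^2\Big)^{1/2}.
\]
Let $g=(\sum_xg_x^2)^{1/2}$. In both cases $\osc_ZF\le C|Z|^{1/2}\sum_{x\in Z}g_x$. Hence $\osc_ZF\le C|Z|g$, and $G\le Cg$ for $f=F$.

For type I we have $g=s(F)$, so (\ref{eqn:Lp}) gives $|F|_p\le Cps(F)$. For type II, apply this to the type I operators $L_x$. It gives $|g|_p^2\le\sum_x|g_x|_p^2\le Cp^2s(F)^2$, and then $|F|_p\le Cp^2s(F)$ by (\ref{eqn:Lp}).

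If $Q_j$ is supported on a set $Z$ with $|Z|\le m$, it does not change the coordinates outside $Z$. So in both cases
\[
\norm{F^pQ_j\Omega}\le\norm{Q_j}\,\big||F|+\osc_ZF\big|_{2p}^{\,p}\le\norm{Q_j}\big(C(p+m)^2s(F)\big)^p.
\]
Sum over $j$ and use $\norm{F\xi}\le\norm\xi^{1-1/p}\norm{F^p\xi}^{1/p}$ with $\xi=Q\Omega$. This gives
\[
\norm{FQ\Omega}\le C(p+m)^2s(F)\,w^{1/p}\norm{Q\Omega}^{1-1/p}.
\]
Taking $p$ comparable to $\log(2+w)$ proves the lemma.
\epf

\pf{Lemma \ref{lem:words}}
Let $Q$ have degree $m$ and weight $w$. Then $H^jQ\Omega=\ad_H^j(Q)\Omega$, and $\ad_H^j(Q)$ is a polynomial of degree $m+jk$ and weight at most
\[
w\prod_{i=0}^{j-1}2J_0(m+ik)\le2^mw\,j!\,(4kJ_0)^j .
\]
With $\lambda=1/(8kJ_0)$, it follows that $\norm{e^{\lambda H}Q\Omega}\le2^{m+1}w$.

The Laguerre polynomials $\mathcal L_h(u)=\sum_j\binom hj(-u)^j/j!$ satisfy $|\mathcal L_h(u)|\le e^{u/2}$ for $u\ge0$, and their generating function gives
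\[
e^{itE}=(1-z)\sum_{h\ge0}z^h\mathcal L_h(2\lambda E),\qquad z=\frac{-it}{2\lambda-it}.
\]
(See \cite[(5.1.9), (7.21.3)]{Szego}.) Here $|1-z|\le1$, and $1-|z|\ge c\ell^{-4}$ for $|t|\le\ell^2$. Since $H\ge0$, truncating the series at $h<h_0$ approximates $e^{itH}Q\Omega$ within $C\ell^4e^{-ch_0/\ell^4}2^mw$. The truncated vector is $Q'\Omega$, where $Q'$ has degree $m+kh_0$ and weight $2^{m+h_0}w$. The error is at most $N^{-3n}$ for a suitable
\[
h_0\le C\ell^4\big(m+\log(2+w)+n\ell\big).
\]

Now apply $n$ letters successively to $\Omega$, starting from $Q=1$. Replace $Q$ by $FQ$ for a letter $F$, and by $Q'$ for a letter $e^{itH}$. At every stage $m+\log(2+w)$ is bounded by a constant times a power of $\ell$, both depending on $n$. By Lemma \ref{lem:conc}, each step multiplies $1+\norm{Q\Omega}$ by at most such a factor. Each truncation error is amplified by at most $N^{3n}$, so the total error is at most $n$.
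\epf

\pf{Theorem \ref{th:local}}
For an operator $T$ depending on $N$, and a fixed real power $\theta$ of $N$, we write $T\prec\theta$ if the following holds. For every $n$ and $\epsilon>0$ there are $n'$ and $C$ such that, for all large $N$,
\[
\norm{T\xi}_n\le CN^\epsilon\theta\,\norm\xi_{n'}\qquad\text{for all }\xi.
\]
All such bounds will be uniform in $\Psi,\varphi,A$ and in times $|t|\le\ell^2$. They multiply under products. They are preserved by finite sums, by factors $\ell^c$, and by integration over such times. Letters are $\prec1$, and so is $A$.

Call $T$ {\it negligible} if $\norm T=O(N^{-M})$ for all $M$. Then $T\prec N^{-M}$ for all $M$. Write $T(t)=e^{itH}Te^{-itH}$.

\medskip\noindent{\it Step 1: local approximants.}
Let $R=N^\rho$ with $0<\rho<1$ fixed, and put $\Lambda_R=P(R\ell^3)$. For $R'=N^{\rho'}$ with $0<\rho'\le\rho$, define
\[
W_{R,R'}=\sum_{X\cap\Lambda_{R'}\ne\emptyset,\ \diam X>R}\big(\Psi(X)-\varphi(\Psi(X))\big).
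\]
By (\ref{eqn:center}), the pair terms form a type II operator of size at most $C|\Lambda_{R'}|^{1/2}R^{-\beta}$. The other terms form a type I operator with the same bound. Indeed, the sum of their norms over $X\ni x$ is at most $CR^{-\beta}$ for each $x$, and these sums add up to at most $C|\Lambda_{R'}|R^{-\beta}$. After division by this size bound, both operators are letters. Hence
\begin{equation}
W_{R,R'}\prec R'^{1/2}R^{-\beta}. \label{eqn:W}
\end{equation}

Put $W=W_{R,R}$. We claim that $e^{it(H-W)}\prec1$. Iterate the formula
\[
e^{it(H-W)}=e^{itH}-i\int_0^te^{i(t-s)(H-W)}We^{isH}ds
\]
$q$ times. The terms not containing $e^{is(H-W)}$ are $\prec1$. In the remainder, this unitary stands to the left of $q$ factors $W$. Bounding the $n$ outer letters by $N^{3n}$, the remainder applied to $\xi$ has $\norm\cdot_n$ at most $CN^{3n+\epsilon}R^{q(1/2-\beta)}\norm\xi_{n'}$. As $\beta>1/2$, a large $q$ proves the claim.

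Let $h_R$ be the sum of the $\Psi(X)$ with $X\subset\Lambda_R$ and $\diam X\le R$, and set
\[
Y_R(t)=e^{ith_R}Ae^{-ith_R}\in\fA_{\Lambda_R}.
\]
On $\fA_{\Lambda_R}$ we have $[H,\cdot\,]=[h_R+W+B,\cdot\,]$, where $B$ collects the terms of diameter at most $R$ that meet both $\Lambda_R$ and its complement. A chain of overlapping terms of $h_R$ joining $P$ to the support of $B$ has at least $\ell^3-1$ members. The usual Lieb-Robinson iteration (see \cite[Appendix A]{HastingsKoma}) therefore gives
\[
\norm{[B,Y_R(t)]}\le2\norm B\sum_{j\ge\ell^3-1}\frac{(2kJ_0|t|)^j}{j!}.
\]
As $\norm B\le J_0|\Lambda_R|$, this commutator is negligible for $|t|\le\ell^2$.

By Duhamel's formula, $Y_R(t)-e^{it(H-W)}Ae^{-it(H-W)}$ is negligible. Hence $Y_R(t)\prec1$. Likewise, up to a negligible operator,
\begin{equation}
A(t)-Y_R(t)=i\int_0^te^{i(t-s)H}[W,Y_R(s)]e^{-i(t-s)H}ds. \label{eqn:duhamel}
\end{equation}

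\medskip\noindent{\it Step 2: improving the exponent.}
Suppose that, for some $b\ge0$,
\begin{equation}
A(t)-Y_R(t)\prec R^{-b}\qquad\text{for every fixed }\rho\in(0,1). \label{eqn:ind}
\end{equation}
Step 1 gives this for $b=0$. Fix an integer $q$ and set $R_j=R^{j/q}$ for $0\le j\le q$. Write $Y_R(s)=\sum_{j=1}^qD_j$, where $D_1=Y_{R_1}(s)$ and $D_j=Y_{R_j}(s)-Y_{R_{j-1}}(s)$ for $j\ge2$. Then $D_j\in\fA_{\Lambda_{R_j}}$ and $D_j\prec R_{j-1}^{-b}$. By (\ref{eqn:W}),
\[
[W,D_j]=[W_{R,R_j},D_j]\prec R^{-\beta}R_j^{1/2}R_{j-1}^{-b}\le R^{-\beta+1/(2q)+\max\{1/2-b,\,0\}}.
\]
As $q$ is arbitrary, (\ref{eqn:duhamel}) shows that (\ref{eqn:ind}) holds with $b$ replaced by $\min\{\beta,\,b+\beta-1/2\}$. After finitely many repetitions it holds with $b=\beta$.

\medskip\noindent{\it Step 3: the annihilator.}
For bounded $r$, take $a=\tilde A/2$, where $\tilde A=A-\varphi(A)$. For large $r$, take $N=r$ and choose $\rho<1$ with $\rho\beta>\kappa$. Then $\Lambda_R\subset P(r)$. Step 2 and Lemma \ref{lem:words} give
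\[
\norm{(A(t)-Y_R(t))\Omega}\le Cr^{-\kappa}/\ell,\qquad|t|\le\ell^2.
\]
Using a Gaussian filter as in \cite{HastingsKoma}, define
\[
T=\int_{1/r}^{\ell^2}e^{-t^2/(2\ell^2)}\,\frac{Y_R(t)-Y_R(-t)}{\pi t}\,dt ,
\]
a selfadjoint element of $\fA_{P(r)}$. Replacing $Y_R(\pm t)$ by $A(\pm t)$ changes $T\Omega$ by $O(r^{-\kappa})$. Extending the integral to $(0,\infty)$ then changes it by $O(1/r)$, because $\norm{HA\Omega}\le2kJ_0$. The resulting vector is
\[
\frac{2i}\pi\int_0^\infty e^{-t^2/(2\ell^2)}\frac{\sin tH}t\,\tilde A\Omega\,dt=i\erf(\ell H/\sqrt2)\,\tilde A\Omega .
\]
By the gap, it differs from $i\tilde A\Omega$ by at most $e^{-\gamma^2\ell^2/2}$. Thus $a=(\tilde A+iT)/2$ has the required properties.
\epf

\section{Split Property and Spectral Gap.}\label{SecSplit}
We write $S(\cdot)$ for the entropies of the restrictions of $\varphi$, and juxtaposition for unions of disjoint sets. As usual,
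\begin{gather*}
S(O|\Gamma)=S(O\Gamma)-S(\Gamma),\qquad I(O:\Gamma)=S(O)-S(O|\Gamma),\\
I(O:\Delta|\Gamma)=S(O|\Gamma)-S(O|\Gamma\Delta).
\end{gather*}
We use strong subadditivity in the forms $I(O:\Delta|\Gamma)\ge0$ and $S(O|\Gamma)+S(O|\Delta)\ge0$. We also use two further facts about finite dimensional systems.
\begin{description}
\item[(a)] $S(O|\Gamma)$ is uniformly continuous in the trace norm, with a modulus depending only on the dimension of $O$ \cite{AlickiFannes}.
\item[(b)] For each density matrix $\varrho_{\Gamma\Delta}$ there is a channel $\mathcal R$ from $\Gamma$ to $\Gamma\Delta$ such that every extension $\varrho_{O\Gamma\Delta}$ satisfies
\[
\norm{\varrho_{O\Gamma\Delta}-({\rm id}\otimes\mathcal R)(\varrho_{O\Gamma})}_1\le2\sqrt{I(O:\Delta|\Gamma)}.
\]
This is the trace norm form of the theorem of \cite{SFR}. Taking $O$ trivial shows that $\mathcal R(\varrho_\Gamma)=\varrho_{\Gamma\Delta}$ exactly.
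\end{description}

For a finite interval $\Lambda$, let $V_\Lambda$ be the sum of the $\Psi(X)$ that meet both $\Lambda$ and $\Lambda^c$. Let $\lambda_\Lambda$ be the largest eigenvalue of the density matrix of $\varphi_\Lambda$. Fix $\kappa\in(1/2,\beta)$.

\begin{lem}\label{lem:boundary}
Modulo $\fA_\Lambda+\fA_{\Lambda^c}$, we can write $V_\Lambda=\sum_j(a_j+a_j^*)B_j$. Here $a_j\in\fA_\Lambda$, $\norm{a_j+a_j^*}\le1$, and $B_j=B_j^*\in\fA_{\Lambda^c}$. Each index $j$ comes from terms $\Psi(X)$ with a common value $r_j=\dist(X\cap\Lambda,\Lambda^c)$, and
\[
\norm{a_j\Omega}\le Cr_j^{-\kappa},\qquad \sum_{j:\,r_j=r}\norm{B_j\Omega}\le Cr^{-\beta}.
\]
\end{lem}

\begin{pro}\label{pro:recover}
For every $\epsilon\in(0,1)$ there are $m\in{\bf N}$ and $\eta>0$ with the following property. Let $\Lambda=\Gamma\sqcup\Delta$ be an interval of at least $m$ sites. Let $O_-$ and $O_+$ be the intervals of $m$ sites adjacent to $\Lambda$ on the left and on the right. If $I(O_\pm:\Delta|\Gamma)\le\eta$ for both signs, then
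\[
\lambda_\Lambda\ge(1-\epsilon)\,d^{-|\Gamma|},\qquad
\norm{\varphi_{\Delta\cup\Lambda^c}-\varphi_\Delta\otimes\varphi_{\Lambda^c}}\le4\sqrt\epsilon .
\]
\end{pro}

\pf{Lemma \ref{lem:boundary}}
At most two sites of $\Lambda$ are at distance $r$ from $\Lambda^c$. The pair terms joining such a site $x$ to $\Lambda^c$ add up to $\sum_\mu\frac12\tilde\sigma_x^\mu B_x^\mu$, where
\[
B_x^\mu=2\sum_{y\notin\Lambda}\sum_\nu c_{xy}^{\mu\nu}\tilde\sigma_y^\nu .
\]
Lemma \ref{lem:conc} gives $\norm{B_x^\mu\Omega}\le Cr^{-\beta}$.

A crossing term with $|X|\ge3$ is, modulo $\fA_{\Lambda^c}$, a sum of boundedly many products $AB$ of selfadjoint elements. We can take $A\in\fA_{X\cap\Lambda}$ with $\varphi(A)=0$ and $\norm A\le1$, and $B\in\fA_{X\setminus\Lambda}$ with $\norm B\le C\norm{\Psi(X)}$. If $\dist(X\cap\Lambda,\Lambda^c)=r$, then $X$ contains one of the two sites above and $\diam X\ge r$. So the norms of these $B$ add up to at most $Cr^{-\beta}$.

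Finally, apply Theorem \ref{th:local} with radius $r$ to the factors that lie in $\fA_\Lambda$.
\epf

\pf{Proposition \ref{pro:recover}}
Let $\mathcal R$ be the channel in (b) for $\varphi_\Lambda$, with Kraus operators $R_i$. Let $\{|c\rangle\}$ be an orthonormal basis for the sites of $\Delta$. The operators $K_{ic}=R_i\otimes\langle c|\in\fA_\Lambda$ erase $\Delta$ and then recover it. They satisfy $\sum K_{ic}^*K_{ic}=1$ and, as matrices on $\Lambda$, have rank at most $d^{|\Gamma|}$.

The state $\omega=\sum\varphi(K_{ic}^*\,\cdot\,K_{ic})$ agrees with $\varphi$ on $\fA_\Lambda$ and on $\fA_{\Lambda^c}$. On each of $\fA_{\Lambda\cup O_\pm}$ it is within $2\sqrt\eta$ of $\varphi$. Summing (\ref{eqn:gap}) over the $K_{ic}$, the terms of $H$ inside $\Lambda$ cancel, and we get
\begin{equation}
\gamma\Big(1-\sum|\varphi(K_{ic})|^2\Big)\le\sum\varphi(K_{ic}^*[H,K_{ic}])=\omega(V_\Lambda)-\varphi(V_\Lambda). \label{eqn:energy}
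\end{equation}

Fix $m_0$. Since $\omega$ has the same marginals as $\varphi$, the Schwarz inequality gives
\[
|\omega((a_j+a_j^*)B_j)|\le2\,\omega(a_j^*a_j)^{1/2}\omega(B_j^2)^{1/2}=2\norm{a_j\Omega}\norm{B_j\Omega},
\]
and the same holds for $\varphi$. By Lemma \ref{lem:boundary}, the terms with $\dist(X\cap\Lambda,\Lambda^c)>m_0$ contribute at most $Cm_0^{1-\kappa-\beta}$ to the right side of (\ref{eqn:energy}).

Every other term contains one of at most $2m_0$ sites. By (\ref{eqn:tail}), those of diameter greater than $m$ contribute at most $Cm_0m^{1/2-\beta}$. Each remaining term lies in $\Lambda\cup O_-$ or in $\Lambda\cup O_+$, so together they contribute at most $Cm_0\sqrt\eta$. Choosing first $m_0$, then $m$, then $\eta$, we obtain
\begin{equation}
\sum|\varphi(K_{ic})|^2\ge1-\epsilon. \label{eqn:fidelity}
\end{equation}

If $E$ is the range projection of $K=K_{ic}$, then
\[
|\varphi(K)|^2\le\varphi(E)\varphi(K^*K)\le d^{|\Gamma|}\lambda_\Lambda\,\varphi(K^*K).
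\]
Summing and using (\ref{eqn:fidelity}) gives the first assertion.

For the second, consider the unit vector $\xi=\sum|c\rangle\otimes|i\rangle\otimes K_{ic}\Omega$. Its restriction to the first tensor factor together with $\fA_{\Lambda^c}$ is $\varphi_{\Delta\cup\Lambda^c}$. By (\ref{eqn:fidelity}), $\xi$ has squared overlap at least $1-\epsilon$ with a unit vector of the form $\chi\otimes\Omega$. Hence $\varphi_{\Delta\cup\Lambda^c}$ is within $2\sqrt\epsilon$ of a product state $\psi\otimes\varphi_{\Lambda^c}$. Restriction to $\Delta$ gives $\norm{\psi-\varphi_\Delta}\le2\sqrt\epsilon$, and the assertion follows.
\epf

\pf{Theorem \ref{th:mainSplit} (i)}
Given $\epsilon$, take $m$ and $\eta$ from Proposition \ref{pro:recover}, and put $O=[1,m]$. The sequence $f(n)=I(O:(-n,0])$ is increasing and bounded by $2m\log d$. Choose $n\ge m$ with $f(\infty)-f(n)\le\eta$.

For any $M>n$ and $j\ge0$, set
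\[
\Delta=(-M,-n],\qquad\Lambda_j=(-M-jm,0],\qquad\Gamma_j=\Lambda_j\setminus\Delta .
\]
As $\Gamma_j\supset(-n,0]$, we have $I(O:\Delta|\Gamma_j)\le f(\infty)-f(n)\le\eta$ for all $j$. The left neighbour of $\Lambda_j$ is $O_-=\Gamma_{j+1}\setminus\Gamma_j$, and
\[
I(O_-:\Delta|\Gamma_j)=I(\Delta:\Gamma_{j+1})-I(\Delta:\Gamma_j).
\]
These numbers add up to at most $2|\Delta|\log d$, so one of them is at most $\eta$. (Saturation of mutual information is also used in \cite{BrandaoHorodecki}.)

Proposition \ref{pro:recover} now shows that $\norm{\varphi_{\Delta\cup\rR}-\varphi_\Delta\otimes\varphi_\rR}\le4\sqrt\epsilon$. Since $M$ and $\epsilon$ are arbitrary,
\begin{equation}
\lim_{n\to\infty}\norm{\varphi_{(-\infty,-n]\cup\rR}-\varphi_{(-\infty,-n]}\otimes\varphi_\rR}=0. \label{eqn:decouple}
\end{equation}

As $\varphi$ is pure, $\varphi_\rL$ and $\varphi_\rR$ are factor states. Two factor states of $\fA$ are quasi-equivalent if and only if their restrictions to $[-n,n]^c$ approach each other in norm \cite[Corollary 2.6.11]{BR}. So $\varphi$ is quasi-equivalent to $\varphi_\rL\otimes\varphi_\rR$. Both half-chain factors are therefore of type I, and (i) follows.
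\epf

\pf{Theorem \ref{th:mainSplit} (ii)}
We first bound $\lambda_\Lambda$ from below, uniformly. Take $m$ and $\eta$ for $\epsilon=1/2$, and put
\[
O=[1,m],\quad\Gamma_-=(-n,0],\quad\Gamma_+=(m,m+n],
\]
\[
\delta_n(\varphi)=S(O|\Gamma_-)+S(O|\Gamma_+).
\]
This quantity is non-negative and decreasing in $n$. We claim that it tends to $0$.

For $M>m+n$, let $\Delta_-=(-M,-n]$ and $\Delta_+=(m+n,M]$, and let $E$ be the complement of $(-M,M]$. The GNS space is a tensor product of a space for $(-M,M]$ and a space on which $\fA_E$ acts irreducibly. The density matrix on the latter has finite rank, so $E$ may be treated as a finite purifying system. The cluster property of factor states \cite[Theorem 2.6.10]{BR} shows that $\norm{\varphi_{O\Gamma_-E}-\varphi_{O\Gamma_-}\otimes\varphi_E}\to0$ as $M\to\infty$. By (a) and purity,
\[
S(O|\Gamma_-)=\lim_{M\to\infty}S(O|\Gamma_-E)=-\lim_{M\to\infty}S(O|\Delta_-\Gamma_+\Delta_+).
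\]
As $n\to\infty$ we have, uniformly in $M$,
\[
S(O|\Delta_-\Gamma_+\Delta_+)=S(O|\Gamma_+\Delta_+)+o(1)=S(O|\Gamma_+)+o(1).
\]
The first equality follows from (\ref{eqn:decouple}) and (a). The second holds because $S(O|(m,m+n])$ converges in $n$. This proves the claim.

Let $\mathcal G$ be the set of states that satisfy (\ref{eqn:gap}) for some $k$-body interaction with $\norm\Psi_\beta\le J$. It is weak$^*$ compact. Indeed, along a subsequence the states and each $\Psi(X)$ converge, and the bound $\norm\Psi_\beta\le J$ passes to the limit. By (\ref{eqn:tail}), $[H,Q]$ converges in norm for local $Q$, so (\ref{eqn:gap}) passes to the limit too. The functions $\delta_n$ are continuous on $\mathcal G$. Dini's theorem thus gives a single $n\ge m$ with $\delta_n\le\eta$ on all of $\mathcal G$.

Let $\Lambda$ have more than $2n$ sites. Let $\Gamma$ consist of its first $n$ and last $n$ sites, and put $\Delta=\Lambda\setminus\Gamma$. If the right endpoint of $\Lambda$ is $0$, strong subadditivity gives
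\[
I(O:\Delta|\Gamma)=S(O|\Gamma)-S(O|\Lambda)\le S(O|\Gamma_-)+S(O|\Gamma_+)\le\eta .
\]
The set $\mathcal G$ is invariant under translations and reflection, so this bound holds at both ends of every such $\Lambda$. Proposition \ref{pro:recover} yields
\begin{equation}
\lambda_\Lambda\ge\tfrac12d^{-2n}, \label{eqn:lambda}
\end{equation}
which is trivially true for shorter intervals as well.

It remains to bound the width of the entanglement spectrum. For finite range interactions, such bounds appear in \cite{AHS} and \cite{OpenAI}. Write the Schmidt decomposition for $\Lambda$ as $\Omega=\sum_u\sqrt{p_u}\,e_u\otimes f_u$ with $p_u>0$, and put
\[
K=\sum_uK_u|e_u\rangle\langle e_u|\in\fA_\Lambda,\qquad K_u=-\log p_u .
\]
As $K$ commutes with the density matrix, the elements of $\fA_\Lambda+\fA_{\Lambda^c}$ in $H$ do not contribute to $\varphi([K,[H,K]])$. For a term $AB=(a_j+a_j^*)B_j$ of Lemma \ref{lem:boundary}, with matrix elements taken between Schmidt vectors,
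\[
\varphi([K,[AB,K]])=-\sum_{u,v}\sqrt{p_up_v}\,(K_u-K_v)^2A_{uv}B_{uv}.
\]
Let $p_{uv}^-$ and $p_{uv}^+$ be the smaller and the larger of $p_u$ and $p_v$. Then
\[
\sum p^-_{uv}|A_{uv}|^2\le4\norm{a_j\Omega}^2,\qquad\sum p^+_{uv}|B_{uv}|^2\le2\norm{B_j\Omega}^2 .
\]
Put $\theta=1-1/(2\kappa)\in(0,1)$. Since $p_{uv}^-=p_{uv}^+e^{-|K_u-K_v|}$, we also have
\[
\sum p_{uv}^-|K_u-K_v|^{4/\theta}|A_{uv}|^2\le C\sum p_{uv}^+|A_{uv}|^2\le 2C .
\]
The Schwarz and H\"older inequalities give
\[
|\varphi([K,[AB,K]])|\le C\norm{a_j\Omega}^{1-\theta}\norm{B_j\Omega}\le Cr_j^{-1/2}\norm{B_j\Omega}.
\]
By (\ref{eqn:var}) and Lemma \ref{lem:boundary}, $\Var K\le C\sum_rr^{-1/2-\beta}\le C$.

Finally, $K$ has mean $S(\Lambda)$ and takes the value $-\log\lambda_\Lambda$ with probability at least $\lambda_\Lambda$. Hence
\[
S(\Lambda)\le-\log\lambda_\Lambda+(\Var K/\lambda_\Lambda)^{1/2},
\]
and (\ref{eqn:lambda}) completes the proof.
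\epf

\pf{Theorem \ref{th:mainSplit} (iii)}
Take $d=2$. Let $\Psi(\{x\})=n_x$ be the projection onto spin up, and let $b_x$ be the lowering operator. For $j\ge0$ and $N=2^j$, consider the blocks $\Lambda_+=[N,2N)$ and $\Lambda_-=-\Lambda_+$, and put
\[
X_\pm=\sum_{x\in\Lambda_\pm}(b_x+b_x^*),\qquad \calN_\pm=\sum_{x\in\Lambda_\pm}n_x,\qquad \calN=\calN_++\calN_- .
\]
Couple the two blocks by $V=X_+X_-/(10N)$, and include no other terms. The stated bounds on $\Psi$ are immediate.

For $b=\sum_{x\in\Lambda_\pm}b_x$ we have $b^*b\le N\calN_\pm$ and $bb^*\le b^*b+N$. Hence $X_\pm^2\le N(4\calN_\pm+2)$, and so $V^2\le(\calN+1)^2/25$. Therefore
\[
\calN+V\ge\tfrac45\calN-\tfrac15,
\]
and the second eigenvalue of $\calN+V$ is at least $3/5$. Testing on the span of the empty state and its image under $V$ shows that the lowest eigenvalue lies in $[-1/5,-e_0]$, where $e_0=\sqrt{1.01}-1$. Let $\Omega_j$ be the corresponding unit eigenvector. The product $\varphi$ of all the $\Omega_j$, with the site $0$ empty, has gap at least $3/5$.

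The eigenvalue equation gives $\norm{\calN\Omega_j}\le\norm{V\Omega_j}+1/5$. Together with $\norm{V\Omega_j}\le(\norm{\calN\Omega_j}+1)/5$, this yields $\norm{V\Omega_j}\le3/10$. Moreover $(\Omega_j,V\Omega_j)\le-e_0$.

The parity $P_+=(-1)^{\calN_+}$ anticommutes with $V$. If $\xi$ is either component of $\Omega_j$ in the eigenspaces of $P_+$, then $2\,{\rm Re}(\xi,V\Omega_j)=(\Omega_j,V\Omega_j)$. Hence both components have norm at least $e_0$. Also $\Omega_j$ is an eigenvector of $P_+P_-$, where $P_-=(-1)^{\calN_-}$. It follows that
\[
|\varphi(P_+P_-)-\varphi(P_+)\varphi(P_-)|\ge4e_0^4
\]
for every $j$. By the criterion for quasi-equivalence quoted above, $\varphi$ is not split.

The density matrix of $\Omega_j$ on $\Lambda_+$ commutes with $P_+$, so its largest eigenvalue is at most $1-e_0^2$. Thus the entropy of $[1,2^j)$ grows at least linearly in $j$.
\epf

\begin{cor}
The bound of Theorem \ref{th:mainSplit} (ii) holds for finite chains with a unique ground state and gap at least $\gamma$, uniformly in their length.
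\end{cor}
To see this, extend the chain to $\bfZ$ by decoupled sites, each with an on-site gap $\gamma$.

\begin{cor}
Let a finite group $G$ act on every site by the same projective unitary representation, with non-trivial class in $H^2(G,U(1))$. If $\norm\Psi_\beta<\infty$ for some $\beta>1/2$, then no translation invariant, $G$ invariant ground state has a spectral gap.
\end{cor}
Indeed, Y.~Ogata, Y.~Tachikawa and H.~Tasaki \cite{OTT} showed that no pure split state has these two invariances.

\section{$U(1)$ Gauge Symmetry.}\label{SecU1}
Let $q_x=\tau_x(q_0)$ be a selfadjoint one-site charge with integer eigenvalues. For spin $1/2$ it is the projection onto spin up, and for spinless Fermions $q_x=c_x^*c_x$. The interaction is gauge invariant if each $\Psi(X)$ commutes with $\sum_{x\in X}q_x$.

\begin{pro}\label{pro:filling}
Consider a spin chain with any $d$, or spinless Fermions. Suppose that $\Psi$ and $\varphi$ are translation and gauge invariant, that $\norm\Psi_{1/2}<\infty$, and that $\varphi$ satisfies (\ref{eqn:gap}). Then $\varphi(q_0)$ is an integer.
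\end{pro}
When $q_0$ is a projection, this forces $\varphi(q_x)=0$ for all $x$ or $\varphi(q_x)=1$ for all $x$. So Theorem \ref{th:main} follows from the proposition.

We use the local twist of \cite{AffleckLieb} and \cite{YOA}, but we do not estimate its energy. Instead we show that its generator has small variance. For Fermions, the following substitute for Lemma \ref{lem:conc} is needed. Let $\chi_\mu$ run over the Majorana operators $c_x+c_x^*$ and $i(c_x-c_x^*)$.

\begin{lem}\label{lem:fermi}
Assume (\ref{eqn:sum}) and (\ref{eqn:gap}) for spinless Fermions.
\\
(i) If $F$ is of type I with even terms, then $\Var F\le Cs(F)^2$.
\\
(ii) If $F=\frac i4\sum a_{\mu\nu}\chi_\mu\chi_\nu$, with $a$ real, antisymmetric and absolutely summable, then $\Var F\le C\sum a_{\mu\nu}^2$.
\end{lem}

\pf{Lemma \ref{lem:fermi}}
We may take the sums to be finite. By (\ref{eqn:var}), it suffices to bound $\norm{[F,[H,F]]}$. In case (i), with $g_x=\sum_{X\ni x}\norm{F_X}$, this norm is at most
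\[
4\sum_{X\cap Z\ne\emptyset}\norm{\Psi(Z)}\norm{F_X}\sum_{x\in X\cup Z}g_x\le8kJ_0\,s(F)^2 .
\]

In case (ii), put $\zeta_\mu=\sum_\nu a_{\mu\nu}\chi_\nu$ and $b_\mu=[\chi_\mu,H]$. Then $\norm{\zeta_\mu}^2=\sum_\nu a_{\mu\nu}^2$ and $[F,\chi_\mu]=-i\zeta_\mu$. Also $[F,H]=\frac i4\sum_\mu[b_\mu,\zeta_\mu]$. Therefore
\begin{equation}
[F,[F,H]]=\frac i4\sum_\mu\big[[F,b_\mu],\zeta_\mu\big]+\frac14\sum_\nu\Big[\sum_\mu a_{\mu\nu}b_\mu,\ \zeta_\nu\Big]. \label{eqn:double}
\end{equation}
Write $\mu\in Z$ if $\chi_\mu$ belongs to a site of $Z$. Expanding in monomials shows that $\norm{[F,T]}\le C\norm T\sum_{\nu\in Z}\norm{\zeta_\nu}$ for $T\in\fA_Z$ with $|Z|\le k$. So the first sum in (\ref{eqn:double}) has norm at most
\[
C\sum_Z\norm{\Psi(Z)}\Big(\sum_{\nu\in Z}\norm{\zeta_\nu}\Big)^2\le C\sum a_{\mu\nu}^2 .
\]

For a real vector $u$, we have $\sum_\mu u_\mu b_\mu=\sum_Zo_Z$ with $o_Z=[\sum_{\mu\in Z}u_\mu\chi_\mu,\Psi(Z)]$. The $o_Z$ are odd and anti-selfadjoint, and those with disjoint supports anticommute. Hence
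\[
\Big\Vert\sum_\mu u_\mu b_\mu\Big\Vert^2\le\sum_{Z\cap Z'\ne\emptyset}\norm{o_Z}\norm{o_{Z'}}\le4kJ_0^2\sum_\mu u_\mu^2 .
\]
This bounds the second sum in (\ref{eqn:double}) by $C\sum a_{\mu\nu}^2$ as well.
\epf

\pf{Proposition \ref{pro:filling}}
Let $L$ and $M$ be positive integers. Let $f$ equal $1$ on $[0,M]$, vanish outside $(-L,M+L)$, and be linear in between. Put
\[
Q=\sum_xf(x)q_x,\qquad G=i[H,Q].
\]
Then $\varphi(G)=0$. The function $f$ has total variation $2$ and slope at most $1/L$. So for any set $X$ of diameter $r$,
\begin{equation}
\sum_x\big(\osc_{X+x}f\big)^2\le2r\min\{1,r/L\}, \label{eqn:osc}
\end{equation}
where $\osc_Xf=\max_Xf-\min_Xf$.

By gauge invariance, $\norm{[\Psi(X),Q]}\le C\norm{\Psi(X)}\osc_Xf$. The terms of $G$ with $|X|\ge3$ form, up to a constant, a type I operator. By (\ref{eqn:osc}) and Minkowski's inequality, its size is at most
\[
\epsilon_L'=C\sum_{X\ni0,\ |X|\ge3}\norm{\Psi(X)}\big(\diam X\cdot\min\{1,\diam X/L\}\big)^{1/2}.
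\]

A pair term contributes $(f(x)-f(y))\,i[\Psi(\{x,y\}),q_x]$ to $G$. Consider spins first. The one-site density matrices commute with the charge, and $[\Psi(\{x,y\}),q_x]=-[\Psi(\{x,y\}),q_y]$. So both partial expectations of this contribution vanish, which means that it has the form (\ref{eqn:center}). For Fermions, a gauge invariant pair term is a hopping term plus a function of $q_x$ and $q_y$, so the contribution is quadratic.

The pair part of $G$ is therefore, up to a constant, of type II or as in Lemma \ref{lem:fermi} (ii). The $\ell^2$ norm of its coefficients is at most
\[
\epsilon_L''=C\Big(\sum_{r\ge1}r\,\norm{\Psi(\{0,r\})}^2\min\{1,r/L\}\Big)^{1/2}.
\]
By (\ref{eqn:var}) and Lemma \ref{lem:conc} or Lemma \ref{lem:fermi},
\[
(\Var Q)^{1/2}\le\gamma^{-1}\norm{G\Omega}\le C(\epsilon_L'+\epsilon_L'')=:\epsilon_L .
\]
The number $\epsilon_L$ does not depend on $M$. It tends to $0$ as $L\to\infty$, by dominated convergence.

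Let $\rho=\varphi(q_0)$, so that $\varphi(Q)=\rho(M+L)$. Since $e^{2\pi iq_x}=1$, we have $e^{2\pi iQ}=U_-\tau_M(U_+)$, where $U_\pm$ are gauge invariant local unitaries independent of $M$. Hence
\[
\big|\varphi(U_-\tau_M(U_+))-e^{2\pi i\rho(M+L)}\big|\le2\pi\epsilon_L .
\]
The operators $\tau_M(U_+)$ commute asymptotically with $\fA$, and $\varphi$ is pure. So $\varphi(U_-\tau_M(U_+))$ converges to $\varphi(U_-)\varphi(U_+)$ as $M\to\infty$. Comparing $M$ with $M+1$ gives $|e^{2\pi i\rho}-1|\le4\pi\epsilon_L$. Letting $L\to\infty$, we conclude that $\rho$ is an integer.
\epf

\end{document}
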